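# The capacity of Gaussian and discrete memoryless broadcast channels is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-receiver MIMO Gaussian broadcast channel has explicit capacity formulas, with or without confidential messages. We prove that no such formulas exist for more receivers. For three receivers and two degraded message sets, no algorithm approximates the capacity region to within a constant. This holds for Gaussian channels with rational gains and for finite-alphabet memoryless channels, and three is the smallest possible number of receivers. The same conclusion holds for the four-receiver Gaussian channel with confidential messages and for the compound Gaussian wiretap channel. The proof reduces from MIP\* = RE. Its main step is an extremal inequality that extracts a quantum strategy from any nearly optimal classical code.

## 1. Introduction

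A *Gaussian broadcast channel* has outputs $Y_i=H_iX+Z_i$, where the $H_i$ are rational matrices and the noises are standard Gaussian and independent over time. As in Liu, Liu, Poor and Shamai [1], every transmitted block obeys a matrix power constraint, which we take to be
$$\frac1n\sum_{j=1}^n X_jX_j^T\preceq I .$$
Encoders may be random, the average error probability must vanish, and rates are in nats. A message $W$ is *secret* from a receiver with output $Y$ if $I(W;Y^n)=o(n)$.

### Previous results

The secrecy capacity region for two receivers with confidential messages was found in [1], and a common message was added in [2]. Log-determinant formulas are also known for any number of private messages [3], for two receivers with private and common messages [4], and for many receivers with one external eavesdropper [5]. General message sets for three receivers have remained open. So have confidential messages for more than two receivers, and the general compound wiretap channel [6].

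For finite alphabets, Körner and Marton [7] solved the two-receiver problem with degraded message sets, and Nair and El Gamal [8] solved a class of three-receiver problems. Nair and Yazdanpanah [9] showed that superposition coding is suboptimal for the three-receiver problem studied here. Huang, Liu and Liu [10] recently showed that Marton's inner bound is suboptimal for two receivers. Each of these negative results refutes one formula. They leave open whether some other computable formula exists, a question that goes back to Körner [11].

Capacity is known to be uncomputable for channels with memory [12], and so is a restricted entanglement-assisted zero-error capacity [13]. Agarwal [14] asked whether this can happen for memoryless networks. Network coding solvability and membership in the entropic region or its closure are undecidable [15–17]. Those are exact decision problems with unboundedly many terminals or variables, and they do not rule out approximation. To my knowledge, no inapproximability result of the following kind was known for a classical memoryless network.

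### New results

With *degraded message sets*, receivers $0,1,2$ decode a message $W_0$, and receivers $1,2$ also decode a message $W_1$.

**Theorem 1.** There is an algorithm that maps a Turing machine $\mathcal M$ to a three-receiver Gaussian broadcast channel and positive rationals $R_0,R_1$. The capacity region $\mathcal C$ of this channel with degraded message sets satisfies:

- if $\mathcal M$ halts, then $(R_0+1,R_1+1)\in\mathcal C$;
- if $\mathcal M$ does not halt, then $(R_0,R_1)\notin\mathcal C$.

**Theorem 2.** From $\mathcal M$ one can also compute the following.

(a) A four-receiver Gaussian broadcast channel, in which each receiver's message must be secret from each other receiver, and a rational rate vector $S$. If $\mathcal M$ halts, $S+(1,1,1,0)$ is in the secrecy capacity region. Otherwise $S$ is not.

(b) A compound Gaussian wiretap channel, with one message, three legitimate receivers and two non-colluding eavesdroppers, and a rational $S$. The secrecy capacity is at least $S+1$ if $\mathcal M$ halts, and less than $S$ otherwise.

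**Theorem 3.** Theorem 1 also holds for discrete memoryless broadcast channels with finite alphabets, rational transition probabilities and no input constraint.

By [4] and [7], the number of receivers in Theorems 1 and 3 cannot be reduced. The numbers of antennas and the alphabet sizes depend on $\mathcal M$.

By a *finite-letter formula* we mean a union of regions given by finitely many non-strict linear inequalities between rates and entropies. The union runs over joint distributions on computably bounded alphabets, subject to marginal and Markov constraints. In the Gaussian case, entropies are replaced by log-determinants, and distributions by finitely many matrices of computably bounded size and norm.

**Corollary 4.** None of these capacity regions is given by a finite-letter formula, or by the intersection of a computable sequence of such formulas. The region in Theorem 1 is also uncomputable under a total power constraint.

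### Method

In the intended code, some antennas send a Gaussian vector $x$ and others send $y=Lx$. Here $L$ is an orthogonal matrix acting across antennas and time. The blocks of $L$ encode a strategy for a nonlocal game, so the block length plays the role of the Hilbert space dimension. The main work is the converse, where we recover such an $L$ from the posterior covariance of an arbitrary, possibly nonlinear, code. The core of the channel is a product of two reversely degraded channels, like the erasure example of [9].

**Notation.** The norms $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ are the operator, Frobenius and trace norms. A matrix $M$ acting on one letter acts on a block of $n$ letters as $M\otimes I_n$. **Every constant in $O(\cdot)$ is computable from $\mathcal M$.** It does not depend on $n$, on the input distribution, or on the small parameter in question.

## 2. An undecidable matrix problem

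We use the theorem of Ji, Natarajan, Vidick, Wright and Yuen [18], in the synchronous form that follows from Bowen, Chapman and Vidick [19, Theorem 1.1].

A *game* has finitely many questions $q$, answers $a\in\{1,\dots,k_q\}$, a distribution $\mu$ on pairs of questions, and a list of losing tuples $(q,a,q',a')$ with $\mu(q,q')>0$. A *strategy* is a family of orthogonal projections $P_{qa}$ on some $\mathbb C^n$ with $\sum_aP_{qa}=I$ for each $q$. Its *loss* is the sum of $\mu(q,q')\tau(P_{qa}P_{q'a'})$ over the losing tuples, where $\tau$ is the normalized trace.

**Theorem A** [18, 19]. From $\mathcal M$ one can compute a game such that some strategy has loss $0$ if $\mathcal M$ halts, and every strategy has loss at least $1/2$ otherwise.

We convert this into a single quadratic objective. The idea that second moments of unitaries suffice for such questions comes from work of Kirchberg and of Dykema and Juschenko [20].

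**Lemma 5.** From $\mathcal M$ one can compute an integer $r$, rationals $\kappa_0\in(0,r/2)$ and $\gamma>0$, and rational symmetric $r\times r$ matrices $C,D,G$, with $D$ diagonal and
$$0\prec C\preceq \tfrac12I,\qquad 0\prec D\preceq\tfrac12I,\qquad \tfrac12I\prec G\preceq I,$$
that have the following property. Put $Q=(I+G)^{-1}$ and
$$\nu(L)=\tfrac1n\operatorname{tr}(CLQL^T),$$
and let $\mathcal O_n$ be the set of orthogonal $rn\times rn$ matrices that commute with $D$.

- If $\mathcal M$ halts, then $\nu(L)=\kappa_0$ for some $n$ and some $L\in\mathcal O_n$.
- Otherwise $\nu(L)\ge\kappa_0+\gamma$ for all $n$ and all $L\in\mathcal O_n$.

*Proof.* Let $J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. Consider the following linear equations in orthogonal $2n\times2n$ unknowns $E,V_{qa},V'_{qa},V''_\ell$, where $\ell=(q,a,q',a')$ runs over the losing tuples:
$$
\begin{gathered}
JE=EJ,\qquad JV_{qa}=V_{qa}J,\qquad 5V'_{qa}=3E+4JV_{qa},\\
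\sum_aV_{qa}=(k_q-2)E,\qquad V''_\ell=V_{qa}+V_{q'a'}-E.
\end{gathered}\tag{1}
$$

A strategy of loss $0$ gives a solution. Identify $\mathbb C^n$ with $\mathbb R^{2n}$ so that $J$ is multiplication by $i$, and take $E=I$ and $V_{qa}=I-2P_{qa}$. The matrix $(3I+4iV_{qa})/5$ is unitary. For a losing tuple, $P_{qa}P_{q'a'}=0$, so $I-2(P_{qa}+P_{q'a'})$ is unitary too.

Conversely, suppose every equation holds to within $\delta\le1$ in the norm $\|M\|_\tau=\tau(M^TM)^{1/2}$. Multiply all unknowns on the right by $E^T$. We may then assume $E=I$, with errors at most $2\delta$. For $V=V_{qa}$,
$$(3I+4JV)^T(3I+4JV)=25I+12(JV-V^TJ).$$
The second and third equations therefore give $\|V-V^T\|_\tau=O(\delta)$. The sign of the symmetric matrix $(V+V^T)/2$, with $\operatorname{sign}0=1$, is a nearest orthogonal matrix to it. So $V_{qa}$ is within $O(\delta)$ of $I-2P_{qa}$ for some projection $P_{qa}$.

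For projections $P,P'$ we have $\tau\big((I-2P-2P')^2\big)=1+8\tau(PP')$. The last equation thus gives $\tau(P_{qa}P_{q'a'})=O(\delta)$ for each losing tuple.

Fix $q$ and omit it from the notation. The fourth equation says that $T=\sum_aP_a$ is within $O(\delta)$ of $I$. Hence
$$\sum_{a\ne b}\|P_aP_b\|_\tau^2=\tau(T^2-T)=O(\delta).$$
Let $M=\sum_a aP_a$, and round each eigenvalue of $M$ to a nearest element of $\{1,\dots,k_q\}$. Let $\tilde P_a$ be the resulting spectral projections, which sum to $I$. Then
$$\|(I-\tilde P_a)P_a\|_\tau\le2\|(M-aI)P_a\|_\tau=O(\sqrt\delta).$$
It follows that $\tilde P_a$, $\tilde P_aT$, $\tilde P_aP_a$ and $P_a$ are all within $O(\sqrt\delta)$ of each other. So the $\tilde P_{qa}$ form a strategy of loss $O(\sqrt\delta)$. If $\mathcal M$ does not halt, $\delta$ is therefore at least a computable positive constant.

Now replace each occurrence of an unknown in (1) by a fresh copy, and add an equation saying that the copy equals the original. Both conclusions above persist. In the new system no unknown occurs twice in one equation, and two unknowns share at most one equation.

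Call the unknowns $L_1,\dots,L_p$, and put $r=2p$ and $L=\bigoplus_a L_a$. Let $D=\bigoplus_a d_aI_2$ with distinct rationals $d_a\in(0,\frac12]$. These matrices $L$ are then exactly the elements of $\mathcal O_n$.

Let $\mathcal E(L)$ be the sum of the squared Frobenius norms of the residuals, divided by $n$. Each term of a residual has the form $\alpha L_a\beta$, where $\alpha,\beta$ are rational multiples of $I_2$ or $J$. Whenever terms $\alpha L_a\beta$ and $\alpha'L_b\beta'$ with $a\ne b$ share an equation, define the $2\times2$ blocks
$$C'_{ba}=\alpha'^T\alpha,\qquad Q'_{ab}=\beta\beta'^T.$$
Set all other blocks to zero. Then $C'$ and $Q'$ are symmetric and traceless. Expanding the squares gives $\mathcal E(L)=e_0+\frac1n\operatorname{tr}(C'LQ'L^T)$ for a rational constant $e_0$.

Take $C=\frac14I+\lambda C'$, $Q=\frac35I+\lambda Q'$ and $G=Q^{-1}-I$, with $\lambda>0$ rational and small. Then
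$$\nu(L)=\kappa_0+\lambda^2\mathcal E(L),\qquad \kappa_0=\tfrac{3r}{20}-\lambda^2e_0,$$
and all the claims follow. ∎

## 3. The extremal inequality

An *input* of length $n$ is a jointly distributed pair $(U,X)$, with $X=(X_1,\dots,X_n)$, such that $\frac1n\sum_j\mathbb E X_jX_j^T\preceq I$. It is *bounded* if $X$ is bounded. Noise is always independent of $(U,X)$.

In this section the letters lie in $\mathbb R^r\oplus\mathbb R^r$. We write $X=(x,y)$ with $x,y\in\mathbb R^N$ and $N=rn$. The *observation with precision* $A\succeq0$ is $Y_A=A^{1/2}X+Z$. Put
$$F(A)=\tfrac1nI(X;Y_A\mid U),\qquad \Sigma_A=\operatorname{Cov}(X\mid U,Y_A).$$
The random matrix $\Sigma_A$ has blocks $\Sigma_{xx},\Sigma_{xy},\Sigma_{yx},\Sigma_{yy}$. We abbreviate the precision $\operatorname{diag}(M,K)$ to $(M,K)$. For a single-letter matrix $A$, put $g(A)=\frac12\log\det(I+A)$.

We use three standard facts.

**(F1)** Independent observations with precisions $A$ and $A'$ are together equivalent to one with precision $A+A'$. If $A\preceq A'$, then $Y_A$ can be generated from $Y_{A'}$ using independent noise. Hence $F$ is nondecreasing and subadditive, and $\mathbb E\Sigma_A$ is nonincreasing. Also $F(A)\le g(A)\le\frac12\operatorname{tr}A$.

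**(F2)** [21, 22] For a bounded input, $A\succ0$ and symmetric $B$, the derivatives at $s=0$ are
$$\frac{d}{ds}F(A+sB)=\frac1{2n}\mathbb E\operatorname{tr}(B\Sigma_A),\qquad
\frac{d^2}{ds^2}F(A+sB)=-\frac1{2n}\mathbb E\operatorname{tr}(B\Sigma_AB\Sigma_A)\le0.$$

**(F3)** At precision $(M,K)$, the average of the $n$ single-letter diagonal blocks of $\mathbb E\Sigma_{xx}$ is at most $(I+M)^{-1}$. This follows by using the linear estimator $(I+M)^{-1}M^{1/2}(M^{1/2}x_j+Z_j)$.

For $0<\varepsilon\le1$ and $0\le s\le1$, define
$$A(s)=(G-sD,\ sD+\varepsilon C).$$
The three receivers will have precisions
$$A_0=A(\tfrac12),\qquad A_1=(3I,0),\qquad A_2=A(1).$$
Let $\kappa=\inf_n\min_{L\in\mathcal O_n}\nu(L)$, and note that $\kappa\le r/2$.

**Proposition 6.** Every bounded input, of any length, satisfies
$$\tfrac45F(A_1)+F(A_2)-2F(A_0)\le\tfrac45g(3I)-g(G)-\tfrac\varepsilon2\big(\kappa-O(\varepsilon^{1/24})\big).\tag{2}$$

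Put $\Delta=g(3I)-F(3I,0)\ge0$. We first show that when $\Delta$ is small, the posterior covariance of $x$ is close to that of a Gaussian vector.

**Lemma 7.** At any precision $(M,K)$ with $0\preceq M\preceq2I$,
$$\mathbb E\|\Sigma_{xx}-(I+M)^{-1}\|_1=O\big(n\sqrt{\Delta+\operatorname{tr}K}\big).$$

*Proof.* Put
$$\Omega=(3I-M)^{-1},\qquad \Xi=(I+M)^{-1}+\Omega,\qquad T=\Xi^{-1/2}(\Sigma_{xx}+\Omega)\Xi^{-1/2}.$$
By (F3), $\mathbb E\operatorname{tr}T\le N$. Consider a further observation of $x$ with precision $\Omega^{-1}$. The Gaussian maximum entropy bound and (F1) give
$$\tfrac1{2n}\mathbb E\log\det\big(\Omega^{-1}(\Sigma_{xx}+\Omega)\big)\ge F(3I,K)-F(M,K)\ge g(3I)-\Delta-g(M)-\tfrac12\operatorname{tr}K.$$
Since $\Omega^{-1}\Xi=4(I+M)^{-1}$, this says that $\mathbb E\log\det T\ge-n(2\Delta+\operatorname{tr}K)$. The inequality
$$(\sqrt\lambda-1)^2\le\lambda-1-\log\lambda\qquad(\lambda>0)\tag{3}$$
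now gives $\mathbb E\|T^{1/2}-I\|_2^2\le n(2\Delta+\operatorname{tr}K)$. Finally, use
$$\|T-I\|_1\le\|T^{1/2}-I\|_2\|T^{1/2}+I\|_2,\qquad \mathbb E\|T^{1/2}+I\|_2^2\le4N,\qquad \|\Xi\|\le2.\qquad ∎$$

*Proof of Proposition 6.*

**Step 0: three nonnegative losses.** The conditional entropy power inequality [24] gives
$$e^{2F(I,0)/r}\ge\tfrac13e^{2F(3I,0)/r}+\tfrac23=\tfrac43e^{-2\Delta/r}+\tfrac23\ge2e^{-4\Delta/(3r)}.$$
So $F(I,0)\ge g(I)-\frac23\Delta$. Apply (F2) to $x$ alone, integrate from $G$ to $I$, and use (F3). This gives $F(I,0)-F(G,0)\le g(I)-g(G)$, and therefore
$$F(G,0)\ge g(G)-\tfrac23\Delta.$$

Define
$$\Gamma=2F(A(\tfrac12))-F(A(0))-F(A(1)),\qquad \Lambda=F(G,\varepsilon C)-F(G,0).$$
Both are nonnegative, by (F2) and (F1). The left side of (2) is at most
$$\tfrac45g(3I)-g(G)-\tfrac2{15}\Delta-\Gamma-\Lambda .$$
If $\frac2{15}\Delta+\Gamma\ge r\varepsilon/4$, we are done. So assume $\Delta,\Gamma=O(\varepsilon)$, and put $\delta=\varepsilon^{1/12}$. It remains to prove
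$$\Lambda\ge\tfrac\varepsilon2\big(\kappa-O(\sqrt\delta)\big).\tag{4}$$

**Step 1: given an observation, $y$ is nearly affine in $x$.** Let $B=\operatorname{diag}(-D,D)$. By (F2),
$$\Gamma=\frac1{2n}\int_0^1\min(s,1-s)\,\mathbb E\operatorname{tr}\big(B\Sigma_{A(s)}B\Sigma_{A(s)}\big)\,ds .$$
Hence there is $u\in(0,\delta^4/2]$ such that $\Sigma=\Sigma_{A(u)}$ satisfies $\mathbb E\operatorname{tr}(B\Sigma B\Sigma)=O(n\delta^4)$. Write $Y=Y_{A(u)}$ and $K=uD+\varepsilon C$. Then $\operatorname{tr}K=O(\delta^4)$.

Let $a$ and $b$ consist of the first and last $N$ rows of $\operatorname{diag}(D,D)^{1/2}\Sigma^{1/2}$. Then
$$b^Tb-a^Ta=\Sigma^{1/2}B\Sigma^{1/2}.$$
Choose, measurably in $(U,Y)$, an orthogonal $N\times N$ matrix $R$ with $\operatorname{tr}(Rab^T)=\|ab^T\|_1$. Write $|a|=(a^Ta)^{1/2}$. Polar decomposition gives $\|ab^T\|_1\ge\operatorname{tr}(|a||b|)$.

The Powers–Størmer inequality [23] states that $\|S^{1/2}-T^{1/2}\|_2^2\le\|S-T\|_1$ for $S,T\succeq0$. Thus
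$$\|b-Ra\|_2^2\le\big\||b|-|a|\big\|_2^2\le\|b^Tb-a^Ta\|_1\le\sqrt{2N\operatorname{tr}(B\Sigma B\Sigma)}.$$
Put $L=D^{-1/2}RD^{1/2}$. Then
$$L^TDL=D,\qquad|\det L|=1,\qquad\|L\|,\ \|L^{-1}\|=O(1).\tag{5}$$
Also $\operatorname{tr}\operatorname{Cov}(y-Lx\mid U,Y)=\|D^{-1/2}(b-Ra)\|_2^2$. With $c=\mathbb E[y-Lx\mid U,Y]$ we obtain
$$y=c+Lx+e,\qquad\mathbb E|e|^2=O(n\delta^2),\tag{6}$$
where $c$ and $L$ are functions of $(U,Y)$.

Now take an observation with precision $(M,K)$, where $M\in\{G,I\}$, and generate $Y$ from it as in (F1). Conditioning on $Y$ as well does not change the posterior, and it fixes $c$ and $L$. For this posterior,
$$\Sigma_{yx}=L\Sigma_{xx}+\operatorname{Cov}(e,x\mid\cdot),\qquad\Sigma_{yy}=\Sigma_{yx}L^T+\operatorname{Cov}(y,e\mid\cdot).$$
By Cauchy–Schwarz, both error terms have expected trace norm $O(n\delta)$. Lemma 7 then gives, at precision $(M,K)$,
$$\mathbb E\|\Sigma_{yx}-L(I+M)^{-1}\|_1+\mathbb E\|\Sigma_{yy}-L(I+M)^{-1}L^T\|_1=O(n\delta).\tag{7}$$

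**Step 2: $L$ hardly depends on the noise.** Let $Y'$ be a copy of $Y$ with independent noise, and let $c',L',e'$ be the corresponding objects. By (6),
$$(L-L')x=c'-c+e'-e.$$
Take covariances given $(U,Y,Y')$. This gives
$$\mathbb E\operatorname{tr}\big((L-L')\Sigma_{xx}(L-L')^T\big)=O(n\delta^2),$$
where $\Sigma_{xx}$ is now taken at precision $2A(u)$. By Lemma 7, $\Sigma_{xx}$ is within $O(n\delta^2)$, in expected trace norm, of $(I+2G-2uD)^{-1}\succeq\frac13I$. So $\mathbb E\|L-L'\|_2^2=O(n\delta^2)$. With $\bar L=\mathbb E[L\mid U,X]$,
$$\mathbb E\|L\|_2^2-\mathbb E\|\bar L\|_2^2=\tfrac12\mathbb E\|L-L'\|_2^2=O(n\delta^2).\tag{8}$$

**Step 3: the power constraint bounds $L$.** Write the observation with precision $(I,K)$ as $(x+\xi,\ K^{1/2}y+\xi')$. Let $m$ be the conditional mean of $y$ given $U$ and this observation. By Bayes' formula, the Jacobian of $m$ with respect to the first component of the observation is $\Sigma_{yx}$.

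The Gaussian vector $\xi$ is independent of $(U,X,\xi')$, and $\bar L$ is a function of $(U,X)$. Gaussian integration by parts and (7) give
$$\mathbb E\langle m,\bar L\xi\rangle=\mathbb E\operatorname{tr}(\bar L^T\Sigma_{yx})=\tfrac12\mathbb E\|\bar L\|_2^2+O(n\delta).$$
Also $\mathbb E\langle y,\bar L\xi\rangle=0$. Since $m$ is a conditional expectation of $y$, we have $\mathbb E|2m-y|^2=\mathbb E|y|^2\le N$. Therefore
$$\mathbb E\|\bar L\|_2^2-O(n\delta)\le\mathbb E\langle2m-y,\bar L\xi\rangle\le\tfrac12N+\tfrac12\mathbb E\|\bar L\|_2^2 .$$
Together with (8), this gives
$$\mathbb E\|L\|_2^2\le N+O(n\delta).\tag{9}$$

**Step 4: $L$ is close to $\mathcal O_n$.** Let $L_\circ$ be the orthogonal polar factor of $L$. Apply (3) to the eigenvalues of $L^TL$, whose product is $1$. This gives $\|L-L_\circ\|_2^2\le\|L\|_2^2-N$, which has expectation $O(n\delta)$ by (9). By (5),
$$\|DL-LD\|_2=\|(L^{-T}-L)D\|_2=O(\|L-L_\circ\|_2).$$
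Let $L_d$ be the block diagonal part of $L$ with respect to the eigenspaces of $D$. The last bound shows that $\|L-L_d\|_2=O(\|L-L_\circ\|_2)$.

A blockwise orthogonal polar factor $\hat L$ of $L_d$ lies in $\mathcal O_n$. It is a nearest orthogonal matrix to $L_d$, so $\|L_d-\hat L\|_2\le\|L_d-L_\circ\|_2$. Hence $\mathbb E\|L-\hat L\|_2^2=O(n\delta)$, and
$$\mathbb E\,\nu(L)\ge\mathbb E\,\nu(\hat L)-O(\sqrt\delta)\ge\kappa-O(\sqrt\delta).$$

**Step 5: conclusion.** For $s\le\varepsilon$ we have $sC\preceq K$. Using (F2), (F1) and then (7) with $M=G$,
$$\Lambda=\frac1{2n}\int_0^\varepsilon\mathbb E\operatorname{tr}\big(C\,(\Sigma_{(G,sC)})_{yy}\big)\,ds
\ge\frac\varepsilon{2n}\mathbb E\operatorname{tr}\big(C\,(\Sigma_{(G,K)})_{yy}\big)
\ge\frac\varepsilon2\big(\mathbb E\,\nu(L)-O(\delta)\big).$$
This proves (4). ∎

The next lemma supplies the matching input when $\mathcal M$ halts. Put
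$$f=g(G)+\tfrac12\log(1+\varepsilon\kappa_0)=g(G)+\tfrac12\varepsilon\kappa_0+O(\varepsilon^2).$$

**Lemma 8.** If $\mathcal M$ halts, then for each $\varepsilon$ there is an input, each letter of which is standard Gaussian, such that
$$F(A_1)=g(3I),\qquad F(A_0)=F(A_2)=f+O(\varepsilon^2),\qquad\tfrac1nI(X;Y_{A_0})\ge g(A_0)-\varepsilon^2 .$$

*Proof.* Take $L$ from Lemma 5 with $\nu(L)=\kappa_0$. Double the block length and replace $L$ by $L\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}$. This preserves orthogonality, commutation with $D$, and the value $\nu$.

Let $x$ be standard Gaussian and $y=Lx$. The letter $y_j$ does not depend on $x_j$, so each letter $(x_j,y_j)$ is standard Gaussian. Clearly $F(A_1)=g(3I)$. Since $L^TDL=D$,
$$F(A(s))=\tfrac1{2n}\log\det(I+G+\varepsilon L^TCL)=g(G)+\tfrac\varepsilon2\nu(L)+O(\varepsilon^2).$$

Now concatenate many independent copies of this block, and permute all the letters by a uniformly random permutation $U$. This does not change $F$.

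Fix finite quantizers for a letter of $X$ and a letter of $Y_{A_0}$. The sequence of quantized pairs is exchangeable, so it is uniform on its type class given its type. Its entropy per letter therefore differs by $o(1)$ from the expected entropy of its type. The same holds for the two marginal sequences. By the law of large numbers, the type converges to the single-letter law.

It follows that $\liminf\frac1nI(X;Y_{A_0})$ is at least the quantized single-letter mutual information. The supremum of this over quantizers is $g(A_0)$. ∎

## 4. The channel

For a three-receiver channel and an input $(U,X)$ with output blocks $Y_0,Y_1,Y_2$, put
$$\Theta=I(U;Y_0)+\tfrac25I(X;Y_1\mid U)+\tfrac12I(X;Y_2\mid U).$$

**Proposition 9.** From $\mathcal M$ one can compute a three-receiver Gaussian broadcast channel and positive rationals $R_0,R_1$ with the following properties.

(i) If $\mathcal M$ halts, some input, each letter of which is standard Gaussian, satisfies
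$$I(U;Y_i)>n(R_0+1)\quad(i=0,1,2),\qquad I(X;Y_l\mid U)>n(R_1+1)\quad(l=1,2).$$

(ii) If $\mathcal M$ does not halt, every bounded input satisfies $\Theta\le n(R_0+0.9R_1-1)$.

*Proof.* Let $\varepsilon$ be a small rational, let $k=15r$, and let
$$\beta=\frac{4^r}{(1+\varepsilon\kappa_0)\det(I+G)}-1>0.$$
An input letter is $(x,y,w,v)\in\mathbb R^r\oplus\mathbb R^r\oplus\mathbb R\oplus\mathbb R^k$. The receivers have the following block diagonal precisions.

| receiver | $(x,y)$ | $w$ | $v$ |
|---|---|---|---|
| 0 | $A_0$ | $0$ | $9I_k$ |
| 1 | $A_1$ | $0$ | $10I_k$ |
| 2 | $A_2$ | $\beta$ | $10I_k$ |

Every rational positive semidefinite matrix equals $H^TH$ for a computable rational $H$, by symmetric elimination and the four-square theorem. So this is a channel with rational gains. The component $w$ equalizes receivers 1 and 2, and the component $v$ lets them decode the common message. Put
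$$\rho_0=g(A_0)-f+\tfrac k2\log10,\qquad\rho_1=g(3I)=f+\tfrac12\log(1+\beta).$$
Both numbers are positive.

*Suppose $\mathcal M$ halts.* Use the input of Lemma 8 for $(x,y)$. Let $w$ and $v$ be independent standard Gaussian vectors, and append $v$ to $U$. Then
$$\tfrac1nI(U;Y_0)\ge\rho_0-O(\varepsilon^2),\qquad\tfrac1nI(X;Y_l\mid U)\ge\rho_1-O(\varepsilon^2)\quad(l=1,2).\tag{10}$$
Since $A_0\preceq I$ and $1.1^{15}>4$, we also have, for $l=1,2$,
$$\tfrac1nI(U;Y_l)\ge\tfrac k2\log11\ge r\log2+\tfrac k2\log10\ge\rho_0 .$$

*Suppose $\mathcal M$ does not halt.* Take any bounded input. Let $V$ be the observation of $v$ with precision $10$, and generate from it the observation $V_0$ with precision $9$. Put $h=\frac1nI(v;V\mid U)$. By concavity in the precision, $\frac1nI(v;V_0\mid U)\ge0.9h$.

Compute $F$ for the input $((U,V),(x,y))$. The chain rule gives
$$
\begin{aligned}
\tfrac1nI(X;Y_1\mid U)&=h+F(A_1),\\
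\tfrac1nI(X;Y_2\mid U)&\le h+F(A_2)+\tfrac12\log(1+\beta),\\
\tfrac1nI(X;Y_0\mid U)&\ge0.9h+F(A_0).
\end{aligned}
$$
The last line uses that conditioning on $V$ instead of $V_0$ can only decrease the differential entropy of $Y_{A_0}$. Moreover,
$$I(U;Y_0)=I(X;Y_0)-I(X;Y_0\mid U),\qquad I(X;Y_0)\le n(\rho_0+f).$$
The terms in $h$ cancel in $\Theta$. Proposition 6 and $\kappa\ge\kappa_0+\gamma$ give
$$
\begin{aligned}
\tfrac1n\Theta&\le\rho_0+f+\tfrac14\log(1+\beta)+\tfrac12\Big[\tfrac45F(A_1)+F(A_2)-2F(A_0)\Big]\\
&\le\rho_0+0.9\rho_1-\tfrac\varepsilon4\big(\gamma-O(\varepsilon^{1/24})\big).
\end{aligned}\tag{11}
$$

*Choice of parameters.* Put $\sigma=\varepsilon\gamma/8$. Compute $\varepsilon$ so small that $\sigma<\min(\rho_0,\rho_1)$, the errors in (10) are at most $\sigma/10$, and (11) is at most $\rho_0+0.9\rho_1-\sigma$.

The final channel consists of $m$ parallel copies, where $m\sigma\ge10$. Choose rationals $R_i$ with
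$$1<m(\rho_i-\sigma/10)-R_i<2.$$
They are positive. Independent inputs on the copies give (i). An input of length $n$ for the product is an input of length $mn$ for one copy. In the non-halting case it therefore satisfies
$$\tfrac1n\Theta\le m(\rho_0+0.9\rho_1-\sigma)\le R_0+0.9R_1+3.8-0.81\,m\sigma,$$
which gives (ii). ∎

## 5. Proofs of the main results

### Proof of Theorem 1

Use the channel of Proposition 9. Superposition coding [24], applied to blocks of length $n$, achieves every common rate below $\frac1n\min_iI(U;Y_i)$ together with every second rate below $\frac1n\min_{l=1,2}I(X;Y_l\mid U)$.

If $\mathcal M$ halts, scale the input in (i) by a factor slightly less than $1$. The strict inequalities persist by (F1), and random codewords meet the power constraint with probability tending to $1$. So $(R_0+1,R_1+1)$ is achievable.

Conversely, take reliable codes of rates $(R'_0,R'_1)$ and put $U=W_0$. Fano's inequality gives
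$$nR'_0\le I(U;Y_0)+o(n),\qquad nR'_1\le I(X;Y_l\mid U)+o(n)\quad(l=1,2).$$
If $\mathcal M$ does not halt, (ii) gives $R'_0+0.9R'_1\le R_0+0.9R_1-1$. ∎

### Proof of Theorem 2

We add parallel scalar Gaussian channels, called *pipes*, to the channel of Proposition 9. The symbols $X$ and $Y_i$ still refer to the original channel. A pipe has the same rational gain at every receiver that sees it, and its name also denotes its output block. Choose pipe capacities
$$c_0\in(R_0+1,\,R_0+1.1),\qquad c_1\in(R_1+1,\,R_1+1.1),\qquad c>R_0+R_1+2.$$

If $\mathcal M$ halts, the transmitter uses the code above to send independent uniform keys $K_0,K_1$ of rates $R_0+1$ and $R_1+1$. Receiver 0 learns $K_0$, and receivers 1 and 2 learn $K=(K_0,K_1)$. We write $\oplus$ for a one-time pad.

The pipes use independent Gaussian random codes of power slightly below $1$. The joint power constraint then fails with vanishing probability, and in that event the transmitter sends zero. This adds at most $\log2$ to any leakage.

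**(a)** Add pipes $P_0,P_1,P_2$ of capacities $c_0,c,c$. Receiver $i\in\{0,1,2\}$ sees $(Y_i,P_i)$. Receiver 3 sees only the three pipes. Put
$$S=(R_0,\ R_0+R_1+1,\ R_0+R_1+1,\ 0).$$

If $\mathcal M$ halts, send $W_0\oplus K_0$, $W_1\oplus K$ and $W_2\oplus K$ on the three pipes. Each single message is independent of the triple of pipe inputs. It is also independent of the keys and the other two pipe inputs taken together. So $S+(1,1,1,0)$ is achievable.

Conversely, take reliable and secret codes of rates $S'_i$, and put $U=(W_0,P_0)$. Secrecy from receiver 3 gives $I(W_i;P_i)=o(n)$. By Fano's inequality,
$$nS'_0\le I(U;Y_0)+o(n),\qquad nS'_l\le I(X;Y_l)+o(n)\quad(l=1,2).$$
Secrecy of $W_0$ from receiver $l$ gives
$$I(U;Y_l)=I(W_0;Y_l)+I(P_0;Y_l\mid W_0)\le nc_0+o(n).$$
Since $I(X;Y_l)=I(U;Y_l)+I(X;Y_l\mid U)$, we get $n(S'_l-c_0)\le I(X;Y_l\mid U)+o(n)$. If $\mathcal M$ does not halt, (ii) yields
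$$S'_0+\tfrac25(S'_1-c_0)+\tfrac12(S'_2-c_0)\le R_0+0.9R_1-1 .$$
At $S'=S$ the left side exceeds $R_0+0.9R_1-0.09$. So $S$ is outside the region.

**(b)** Add pipes $P_0,T,P$ of capacities $c_0,c_1,c$. The legitimate receivers see $(Y_0,P_0,T)$, $(Y_1,P)$ and $(Y_2,P)$. The eavesdroppers see copies of $(P_0,P)$ and of $(Y_1,Y_2)$. Put $S=R_0+R_1+1$.

If $\mathcal M$ halts, split the message as $W=(W',W'')$, with rates $R_0+1$ and $R_1+1$. Send $W'\oplus K_0$ on $P_0$, $W''$ on $T$, and $W\oplus K$ on $P$. The first eavesdropper learns at most $W\oplus K$, and the second at most $K$. So the rate $S+1$ is achievable.

Conversely, take reliable and secret codes of rate $S'$. Put $U=(W,P_0,T)$ and $d=I(T;X\mid W,P_0)\ge0$. Then
$$I(W;T\mid P_0)+d=I(W,X;T\mid P_0)\le nc_1.$$
Fano's inequality and secrecy from the first eavesdropper give
$$nS'\le nc_1-d+I(U;Y_0)+o(n)\tag{12}$$
and $nS'\le I(X;Y_l)+o(n)$ for $l=1,2$. Secrecy from the second eavesdropper and the chain rule give $I(U;Y_l)\le nc_0+d+o(n)$. Hence
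$$nS'\le nc_0+d+I(X;Y_l\mid U)+o(n)\quad(l=1,2).\tag{13}$$
Add (12) and the two inequalities (13) with weights $1,\frac25,\frac12$. The total coefficient of $d$ is negative. If $\mathcal M$ does not halt, (ii) gives
$$1.9S'\le c_1+0.9c_0+R_0+0.9R_1-1\le1.9(R_0+R_1)+1.09 .$$
So the secrecy capacity is less than $S$. ∎

*Remark.* In (a), replace receiver 3 by three receivers that see one pipe each. The same code then hides all unintended messages jointly from each receiver, and the converse is unchanged. So (a) also holds under joint secrecy, with six receivers.

### Proof of Theorem 3

We first record a continuity bound that is uniform in the block length. Let $(U,X)$ and $(U,\hat X)$ be inputs to the channel of Proposition 9, with $\mathbb E|X-\hat X|^2\le\lambda^2n$ and $0<\lambda\le1$. Then
$$|I(X;Y_i\mid U)-I(\hat X;\hat Y_i\mid U)|=O(\lambda n).\tag{14}$$
To see this, observe $H_i\hat X$ in noise of variance $1/(1+\lambda)$, and $H_i(X-\hat X)$ in independent noise of variance $\lambda/(1+\lambda)$. Their sum is a version of $Y_i$. Given $U$, the first observation carries at most $I(\hat X;\hat Y_i\mid U)+O(\lambda n)$ nats, by (F1). The second carries at most
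$$\tfrac12(1+1/\lambda)\,\mathbb E|H_i(X-\hat X)|^2=O(\lambda n)$$
nats. This proves one direction of (14), and the other is symmetric. Applying (14) also with constant $U$ gives the same bound for $I(U;Y_i)$.

Let the Gaussian channel have $t$ inputs, and fix a small rational $\lambda$. Find $p\ge2$ and a finite set $\mathcal X$ of rational $t\times p$ matrices $\xi$ with $\xi\xi^T\preceq pI$, such that a standard Gaussian $t\times p$ matrix has expected squared distance less than $\lambda^2p$ from $\mathcal X$. These exist by the law of large numbers.

Let $\hat\xi$ be the point of $\mathcal X$ nearest to that Gaussian matrix. Find finite partitions of the three $p$-letter output spaces into rational boxes such that, for the input $\hat\xi$, quantizing each output loses less than $\lambda$ of mutual information. Both searches test strict inequalities between computable numbers, so they terminate. We obtain a discrete memoryless channel with input alphabet $\mathcal X$ and quantized outputs.

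Suppose $\mathcal M$ does not halt. Any input of length $n$ to the discrete channel is a bounded input of length $np$ to the Gaussian channel. Quantizing the outputs can only decrease $\Theta$. So
$$\Theta\le np(R_0+0.9R_1-1).$$

Suppose $\mathcal M$ halts. Take $p$ independent copies of the input in (i). Their $j$th letters form a standard Gaussian $t\times p$ matrix, which we round to $\mathcal X$. By (14), rounding changes each of the five informations in (i) by $O(\lambda np)$. Write $[\cdot]$ for output quantization. Since the channel is memoryless, quantization costs each information at most
$$I(\hat X;\hat Y\mid[\hat Y])\le\sum_{j=1}^nI(\hat X_j;\hat Y_j\mid[\hat Y_j])\le\lambda n.$$
For a small enough computable $\lambda$, the five informations exceed $np(R_0+\frac34)$ and $np(R_1+\frac34)$ respectively.

Finally, replace the transition probabilities by rational ones within total variation distance $\theta<\frac12$. By coupling and Fano's inequality, each conditional output entropy changes by at most $n\big(h_2(\theta)+\theta\log|\mathcal Y_i|\big)$. Here $h_2$ is the binary entropy and $\mathcal Y_i$ is the output alphabet. Choose $\theta$ so that every information changes by at most $n/4$. The proof of Theorem 1 now applies with the rates $(pR_0,pR_1)$. ∎

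### Proof of Corollary 4

Suppose a rational point lies outside the region of a finite-letter formula. Then the largest violation of the formula's constraints is a positive, computable, continuous function on a compact parameter set. A sufficiently fine grid certifies this. So the points outside the region can be enumerated, uniformly in the channel. The same holds for the intersection of a computable sequence of formulas. If this intersection were the capacity region, Theorems 1–3 would let us enumerate the non-halting machines, which is impossible.

For the total power constraint, take the channel of Proposition 9. Let $\varphi(S)$ be the supremum of $\Theta/n$ over all lengths and all $(U,X)$ with $X$ bounded and average second moment at most $S$. This function is finite and nondecreasing, and it is concave by time sharing. It therefore has a supergradient $W\succeq0$ at $S=I$.

For each invertible rational matrix $T$, consider the channel $(H_iT^{-1})_i$ with total power $\operatorname{tr}(T^TT)$. If $\mathcal M$ halts, then $(R_0,R_1)$ is achievable for every $T$.

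If $\mathcal M$ does not halt, choose $T$ with $T^TT\succeq W$ and $\operatorname{tr}(T^TT-W)\le\frac12$. In the original coordinates, the power constraint reads $\operatorname{tr}(T^TTS)\le\operatorname{tr}(T^TT)$. It implies
$$\varphi(S)\le\varphi(I)+\operatorname{tr}\big(W(S-I)\big)\le R_0+0.9R_1-\tfrac12 .$$
An algorithm that approximates the largest achievable value of $R'_0+0.9R'_1$ under total power could be run on all $T$. It would again enumerate the non-halting machines. ∎

## 6. What remains open

The proofs do not settle confidential messages with exactly three receivers, or secrecy from colluding receivers. They also leave open computability for a fixed number of antennas or a fixed alphabet, and for the general two-receiver discrete broadcast channel with private messages.

## References

1. R. Liu, T. Liu, H. V. Poor, S. Shamai, *Multiple-input multiple-output Gaussian broadcast channels with confidential messages*, arXiv:0903.3786.
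2. R. Liu, T. Liu, H. V. Poor, S. Shamai, *MIMO Gaussian broadcast channels with confidential and common messages*, arXiv:1001.2806.
3. H. Weingarten, Y. Steinberg, S. Shamai, *The capacity region of the Gaussian multiple-input multiple-output broadcast channel*, IEEE Trans. Inf. Theory 52 (2006).
4. Y. Geng, C. Nair, *The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages*, IEEE Trans. Inf. Theory 60 (2014).
5. E. Ekrem, S. Ulukus, *The secrecy capacity region of the Gaussian MIMO multi-receiver wiretap channel*, arXiv:0903.3096.
6. Y. Liang, G. Kramer, H. V. Poor, S. Shamai, *Compound wiretap channels*, EURASIP J. Wireless Commun. Netw. (2009).
7. J. Körner, K. Marton, *General broadcast channels with degraded message sets*, IEEE Trans. Inf. Theory 23 (1977).
8. C. Nair, A. El Gamal, *The capacity region of a class of 3-receiver broadcast channels with degraded message sets*, arXiv:0712.3327.
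9. C. Nair, M. Yazdanpanah, *Sub-optimality of superposition coding region for three receiver broadcast channel with two degraded message sets*, Proc. IEEE ISIT (2017).
10. M. Huang, Y. Liu, Y. Liu, *Sub-optimality of Marton's inner bound for the two-receiver broadcast channel*, arXiv:2608.19869.
11. J. Körner, *The concept of single-letterization in information theory*, in Open Problems in Communication and Computation, Springer (1987).
12. D. Elkouss, D. Pérez-García, *Memory effects can make the transmission capability of a communication channel uncomputable*, arXiv:1601.06101.
13. A. Bhattacharyya, A. Mehta, Y. Zhao, *On the undecidability of quantum channel capacities*, arXiv:2601.22471.
14. M. Agarwal, *Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels*, arXiv:1804.05977.
15. C. T. Li, *Undecidability of network coding, conditional information inequalities, and conditional independence implication*, arXiv:2205.11461.
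16. L. Kühne, G. Yashfe, *On entropic and almost multilinear representability of matroids*, preprint (2022).
17. G. Yashfe, *On the recognition problem for limits of entropy functions*, arXiv:2509.06302.
18. Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, *MIP\* = RE*, arXiv:2001.04383.
19. L. Bowen, M. Chapman, T. Vidick, *The Aldous–Lyons conjecture II: Undecidability*, arXiv:2501.00173.
20. K. Dykema, K. Juschenko, *Matrices of unitary moments*, Math. Scand. 109 (2011).
21. M. Payaró, D. P. Palomar, *Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels*, IEEE Trans. Inf. Theory 55 (2009).
22. G. Reeves, H. D. Pfister, A. Dytso, *Mutual information as a function of matrix SNR for linear Gaussian channels*, Proc. IEEE ISIT (2018).
23. R. T. Powers, E. Størmer, *Free states of the canonical anticommutation relations*, Comm. Math. Phys. 16 (1970).
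24. A. El Gamal, Y.-H. Kim, *Network Information Theory*, Cambridge University Press (2011).
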